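\documentclass[11pt]{amsart}
\usepackage{amsfonts,latexsym,amssymb}
\renewcommand{\H}{\mathbb{H}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\ep}{\varepsilon}
\newcommand{\sm}{\setminus}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\dist}{\operatorname{dist}}

\newtheorem{The}{Theorem}[section]
\newtheorem{Lem}{Lemma}
\newtheorem{Def}{Definition}

\begin{document}

\title[Densities and intrinsic submanifolds in Heisenberg groups]
{{\bf Densities and intrinsic submanifolds in Heisenberg groups}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In the Heisenberg group $\H^n$ with the Kor\'anyi distance, we prove Preiss's density theorem and the Marstrand--Mattila rectifiability criterion in every codimension $k\le n$. We show that both are false in every codimension $n<k<2n$. The positive result rests on the continuity of linking numbers modulo two of uniform measures.
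\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

This paper deals with the density problem in the Heisenberg group $\H^n$: does the mass that a measure gives to small balls force it to live on intrinsic submanifolds? In Euclidean spaces the answer is the theorem of D. Preiss, \cite{Pre}, which completed the work of Besicovitch, Marstrand and Mattila. If the limit of $r^{-s}\mu(B_{x,r})$ as $r\to0$ exists and is positive and finite $\mu$-almost everywhere, then $s$ is an integer and $\mu$ is rectifiable. Finding its counterpart is a basic problem of Geometric Measure Theory in stratified groups.

The natural regular sets of codimension $k$ in $\H^n$ are the level sets of $\R^k$-valued mappings with continuous and surjective horizontal differential. Their Hausdorff dimension is $s=2n+2-k$. For $k\le n$ they are the {\em $\H$-regular surfaces} of B. Franchi, R. Serapioni and F. Serra Cassano, \cite{FSSC}, and are locally intrinsic graphs. For $k>n$ the graph structure is lost. The first case is the transversal intersection of two $\H$-regular surfaces of $\H^1$, which is locally an injective continuous curve by a theorem of G. P. Leonardi and V. Magnani, \cite{LM}. A. Kozhevnikov found that such a curve may have zero or infinite two dimensional measure, \cite{Koz}. The related coarea formula was studied in \cite{MST} and proved for $k=2n$ in \cite{AY}. We will see that the same threshold $k=n$ governs the density problem, and that these curves are responsible for what happens beyond it.

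We use the Kor\'anyi distance and consider Radon measures such that
\begin{equation}\label{bounds}
0<\liminf_{r\to0}\frac{\mu(B_{x,r})}{r^s}\le\limsup_{r\to0}\frac{\mu(B_{x,r})}{r^s}<\infty\qquad\mbox{for $\mu$-a.e. }x.
\end{equation}
The {\em tangent measures} of $\mu$ at $x$ are the weak limits, along sequences $r\to0$, of the measures $\mu_{x,r}(A)=r^{-s}\mu(x\cdot\delta_rA)$. A measure is {\em flat} if it is a Haar measure of a homogeneous subgroup of Hausdorff dimension $s$.

V. Chousionis and J. Tyson proved that the density can exist only for integer $s$, \cite{CT}. A. Merlo solved the density problem in codimension one, \cite{Mer1}, \cite{Mer2}. G. Antonelli and A. Merlo proved that flat tangent measures are almost everywhere unique, provided that they admit a normal complement, \cite{AM}. Together with the classification of V. Chousionis, V. Magnani and J. Tyson, \cite{CMT}, these results settle the problem in $\H^1$. As far as we know, no codimension $2\le k\le 2n$ had been settled for $n\ge2$. Our main results are the following two theorems.

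\begin{The}\label{main}
Let $1\le k\le n$, let $s=2n+2-k$ and let $\mu$ be a Radon measure on $\H^n$ satisfying \eqref{bounds}. The following conditions are equivalent.
\begin{itemize}
\item[(a)] The density $\lim_{r\to0}r^{-s}\mu(B_{x,r})$ exists at $\mu$-a.e. $x$.
\item[(b)] At $\mu$-a.e. point all tangent measures are flat.
\item[(c)] $\mu$ is concentrated on countably many $\H$-regular surfaces of codimension $k$.
\end{itemize}
\end{The}

\begin{The}\label{counter}
Let $n<k<2n$ and let $s=2n+2-k$. There exists a nonzero compactly supported Radon measure $\mu$ on $\H^n$ that satisfies \eqref{bounds}, {\rm (a)} and {\rm (b)}, and whose tangent measures at $\mu$-a.e. point are supported on a whole circle of distinct subgroups. Moreover, $\mu(f^{-1}(0))=0$ for every $\R^k$-valued mapping $f$ with continuous and surjective horizontal differential.
\end{The}

Thus, for $3\le s\le 2n+1$, Preiss's theorem holds in $\H^n$ if and only if $s\ge n+2$. The same is true of the Marstrand--Mattila criterion, which is the implication from (b) to rectifiability. The only dimension that we leave open is $s=2$ with $n\ge2$, see Subsection~\ref{remaining}.

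Let us describe the ideas. Under (a), tangent measures are multiples of uniform measures. The proofs in \cite{Pre} and \cite{Mer1} show, by an analysis of moments, that flat measures are disconnected from the other uniform measures. We neither prove nor use this property. We start from the fact that the support of a uniform measure is an analytic set, due to B. Kirchheim and D. Preiss, \cite{KiP}, and extended to $\H^n$ in \cite{CT}. The support is therefore a cycle modulo two. In Theorem~\ref{continuity} we show that its linking numbers depend continuously on the measure. From the method of moments we only borrow the idea that a second order expansion confines the support to a quadric, see \cite{KoP}, \cite{Pre} and \cite{Mer1}.

Continuity allows us to carry a parity from one scale to all smaller ones, through scales at which $\mu$ need not look flat. This gives Theorem~\ref{projection}: where $\mu$ is close to a plane, almost all transversal horizontal $k$-planes actually meet the set that carries $\mu$. Such planes exist only for $k\le n$. Counting these intersections determines the tangent measures, and we conclude by the criterion of P. Mattila, R. Serapioni and F. Serra Cassano, \cite{MSSC}.

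For Theorem~\ref{counter} we multiply two curves lying in commuting copies of $\H^1$. The first lifts an asymptotically flat snowflake, of the type considered in \cite{DT}. It turns forever and gains length at every scale. The second is a vertical curve of vanishing two dimensional measure, as in \cite{Koz}. We tune it to lose at each scale exactly the factor gained by the first.

\section{Basic facts}\label{basic}

We write the points of $\H^n=\C^n\times\R$ as $x=(z,t)$, and we set
\[
(z,t)\cdot(z',t')=\big(z+z',\,t+t'+2\omega(z,z')\big),\qquad \omega(z,z')={\rm Im}\sum_i\bar z_iz_i'.
\]
The real scalar product of $b,z\in\C^n$ is $\langle b,z\rangle$. Dilations are given by $\delta_r(z,t)=(rz,r^2t)$. The Kor\'anyi distance is $d(x,y)=\|x^{-1}y\|$, where $\|x\|^4=|z|^4+t^2$. The closed ball of center $x$ and radius $r$ is $B_{x,r}$, and $B_r=B_{0,r}$.

For a set $A$ we put $A_{x,r}=\delta_{1/r}(x^{-1}A)$. Convergence of closed sets always means local Hausdorff, or Kuratowski, convergence. The closed sets, including the empty one, form a compact metrizable space, on which we fix a metric $\varrho$.

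Until the end of Section~\ref{proofmain} we assume $1\le k\le n$ and $s=2n+2-k$. The letter $W$ denotes a {\em vertical subgroup} $W=W_1\times\R$, where $W_1$ is a real subspace of $\C^n$ of codimension $k$. Its Lebesgue measure $\cL_W$ satisfies $\cL_W(B_r)=\kappa r^s$, with $\kappa$ independent of $W$. Since $s>n$, the flat measures are the positive multiples of the measures $\cL_W$. The letter $V$ denotes a {\em horizontal subgroup} of dimension $k$, namely a real subspace of $\C^n\times\{0\}$ on which $\omega$ vanishes.

We denote by $\pi_V$ the projection onto the space of cosets $xV$. This space carries an invariant measure $|\cdot|$, the quotient of the Lebesgue measures of $\H^n$ and $V$. Dilations multiply it by $r^s$, so that
\begin{equation}\label{ballproj}
|\pi_V(B_{x,r})|=C_Vr^s.
\end{equation}
The Jacobian of $(w,v)\mapsto wv$ gives
\begin{equation}\label{jac}
|\pi_V(A)|=J(V,W)\,\cL_W(A)\qquad\mbox{for measurable }A\subset W,
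\end{equation}
where $J(V,W)$ is the absolute determinant of the orthogonal projection of $V$ to $W_1^\perp$. The function $J$ is continuous, and is positive exactly when $V\cap W_1=\{0\}$. By outer regularity, if $A_i\to A$ and $E$ is compact, then
\begin{equation}\label{usc}
\limsup_i|\pi_V(A_i\cap E)|\le|\pi_V(A\cap E)|.
\end{equation}

The next lemma is close to an observation of D. Vittone on the currents induced by vertical planes, \cite{Vit}. The symbol $W_1^\omega$ denotes the symplectic orthogonal.

\begin{Lem}\label{twoplanes}
The function $J(\cdot,W)$ is not identically zero. If $J(\cdot,W')$ has the same zeros, then $W_1'=W_1$ or $W_1'=W_1^\omega$.
\end{Lem}
{\sc Proof.}
We show by induction on $k$ that each $u\notin W_1\cup W_1^\omega$ belongs to an isotropic complement of $W_1$. The space $W_1\cap u^\omega$ injects into the symplectic space $u^\omega/\R u$, where its image has codimension $k-1\le n-1$. This image has an isotropic complement, trivially if $k=1$ and by induction otherwise. The preimage of this complement is the required space. On the other hand, $J(V,W')=0$ whenever $V$ contains a nonzero vector of $W_1'$. Hence $W_1'\subset W_1\cup W_1^\omega$, and the claim follows by comparing dimensions. $\Box$

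\medskip
A measure satisfying \eqref{bounds} is asymptotically doubling, so the Vitali covering theorem and the Lebesgue differentiation theorem hold for it, see 2.8.17 and 2.9 of \cite{Fed}. We will use the following known result. The ``if'' part follows from \cite{MSSC}, and the ``only if'' part from the area formula and the density theorem of \cite{JNGV}.

\begin{The}\label{known}
A Radon measure satisfying \eqref{bounds} has property {\rm (c)} if and only if, for $\mu$-a.e. $x$, the measures $\mu_{x,r}$ converge to a flat measure as $r\to0$.
\end{The}

\begin{Def}\rm
A nonzero Radon measure $\nu$ is {\em uniform} if $\nu(B_{x,r})=\kappa r^s$ for all $r>0$ and all $x$ in its support. We denote by $\cF$ the family formed by the supports of uniform measures and by the empty set.
\end{Def}

The family $\cF$ contains every $W$ and is invariant under dilations and left translations. We take two facts from \cite{CT}. Under \eqref{bounds} and (a), at almost every point all tangent measures are positive multiples of uniform measures. Every member of $\cF$ is the zero set of a real analytic function on $\R^{2n+1}$.

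\begin{Lem}\label{inclusion}
Each nonempty $\Sigma\in\cF$ is the support of a unique uniform measure $\nu_\Sigma$, and it is not strictly contained in another member of $\cF$. The family $\cF$ is compact, and $\Sigma_i\to\Sigma\ne\emptyset$ implies that $\nu_{\Sigma_i}\to\nu_\Sigma$ weakly.
\end{Lem}
{\sc Proof.}
Let $\nu,\nu'$ be uniform, with supports $\Sigma\subset\Sigma'$. By differentiation, $\nu$ is the restriction of $\nu'$ to $\Sigma$. The two measures agree on all balls centered at a point of $\Sigma$, so $\nu=\nu'$. Any sequence of uniform measures has a weakly convergent subsequence. The lower bound on the mass of balls makes the supports converge to the support of the limit, which is then uniform or zero. $\Box$

\medskip
All chains have coefficients in $\Z_2$, and homology is reduced. For $\Sigma\in\cF$, let $\Sigma^*$ be the set of points near which $\Sigma$ is an analytic submanifold of codimension $k$, transversal to the horizontal distribution. For $y\in\Sigma^*$, let $W_y$ be the vertical subgroup whose first layer consists of the horizontal vectors tangent to $y^{-1}\Sigma$ at the origin. The Taylor formula for a local defining map shows that $\Sigma_{y,r}\to W_y$ as $r\to0$.

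\begin{Lem}\label{structure}
Let $\Sigma\in\cF$. Then $\Sigma^*$ is open and dense in $\Sigma$, and $\Sigma\sm\Sigma^*$ is a countable union of submanifolds of codimension greater than $k$. We have $H_q(\H^n\sm\Sigma)=0$ for $q\le k-2$. The group $H_{k-1}(\H^n\sm\Sigma)$ is generated by {\em meridians}, namely boundaries of small $k$-discs transversal to $\Sigma^*$ at their centers. There is a homomorphism
\[
\lk_\Sigma:H_{k-1}(\H^n\sm\Sigma)\to\Z_2
\]
that equals one on every meridian.
\end{Lem}
{\sc Proof.}
Stratify the analytic set $\Sigma$ and consider a stratum that is open in $\Sigma$, of dimension $m$. Its Hausdorff dimension is $s$. It is also at most $m+1$, since locally a Euclidean ball of radius $r$ is covered by $C/r$ Kor\'anyi balls of radius $r$. Thus $m\ge s-1>n$, and no open piece of the stratum is horizontal. Its horizontal points form a nowhere dense analytic subset. At the other points $\Sigma$ blows up to a vertical subgroup of Hausdorff dimension $m+1$, which belongs to $\cF$. Hence $m=s-1=2n+1-k$, and the first assertion follows. The assertions on homology follow by general position. Finally, every real analytic set has a fundamental class modulo two, \cite{BH}, and $\lk_\Sigma$ is the linking number with this class. $\Box$

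\section{Continuity of linking numbers}\label{linking}

We first fix some notation. Given $W$, let $z^\perp$ be the component of $z$ orthogonal to $W_1$, and let $S$ be the unit sphere of $W_1^\perp\times\{0\}$. Choose a smooth, nonincreasing, nonzero function $\chi$ with compact support in $[0,\infty)$, and set
\[
\Phi(u)=\int_W\chi\big((|z|^2+u)^2+t^2\big)\,d\cL_W,\qquad u\ge0.
\]
This function is nonincreasing and independent of $W$. We normalize $\chi$ so that $\Phi'(0)=-1$. For a nonempty $\Sigma\in\cF$ define
\[
F_\Sigma(x)=\int\chi(\|x^{-1}y\|^4)\,d\nu_\Sigma(y)-\Phi(0).
\]
By uniformity, $F_\Sigma$ vanishes on $\Sigma$. If $\Sigma_i\to W$, then $F_{\Sigma_i}$ converges in $C^\infty_{loc}$ to
\[
F_W(z,t)=\Phi(|z^\perp|^2)-\Phi(0)=-|z^\perp|^2+O(|z^\perp|^4).
\]
If $F_i\to F_W$ in $C^\infty_{loc}$, $F_i(0)=0$ and $r_i\to0$, the Taylor formula gives
\begin{equation}\label{taylor}
r_i^{-2}F_i(\delta_{r_i}x)-r_i^{-1}\langle\nabla_zF_i(0),z\rangle\to-|z^\perp|^2\qquad\mbox{in }C^\infty_{loc}.
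\end{equation}
This leads to the polynomials $P_b(z,t)=\langle b,z\rangle-|z^\perp|^2$. We observe that
\begin{equation}\label{bperp}
\emptyset\ne\Sigma\in\cF\ \mbox{ and }\ \Sigma\subset P_b^{-1}(0)\quad\Longrightarrow\quad b\in W_1^\perp\ \mbox{ and }\ |z^\perp|\le|b|\mbox{ on }\Sigma.
\end{equation}
Indeed, every limit of $\Sigma_{0,R}$ as $R\to\infty$ lies in $W$, hence equals $W$ by Lemma~\ref{inclusion}. If $b'$ is the component of $b$ in $W_1$, then $\langle b',z\rangle$ is bounded below on $\Sigma$. It is therefore nonnegative on $W$, and $b'=0$. In the situation of \eqref{bperp}, for $y=(z_y,t_y)\in\Sigma$ we also have
\begin{equation}\label{shift}
P_b(yx)=P_{b_y}(x),\qquad\mbox{where }b_y=b-2z_y^\perp\mbox{ and }|b_y|=|b|.
\end{equation}

\begin{The}[Continuity]\label{continuity}
Let $\Sigma_i\to\Sigma$ in $\cF$, and let $\Gamma$ be a $(k-1)$-cycle in $\H^n\sm\Sigma$. Then $\lk_{\Sigma_i}\Gamma=\lk_\Sigma\Gamma$ for all large $i$.
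\end{The}
{\sc Proof.}
We pass to subsequences without mention, and repeatedly use that a compact chain disjoint from a limit set is eventually disjoint from the approximating sets.

If the claim fails, Lemma~\ref{structure} gives a point $y\in\Sigma^*$ such that each small meridian at $y$ has zero linking number with $\Sigma_i$ for large $i$. Let $W=W_y$, and replace $\Sigma_i$ by $(\Sigma_i)_{y,r_i}$, with $r_i\to0$ slowly. We obtain a sequence in $\cF$ with
\[
\Sigma_i\to W\qquad\mbox{and}\qquad\lk_{\Sigma_i}S=0,
\]
which we call a {\em null sequence}.

We say that a null sequence has {\em $l$ equations} if there are smooth maps $H_i:\H^n\to\R^l$, vanishing on $\Sigma_i$, that converge in $C^\infty_{loc}$ to a surjective linear map $H$ of the variable $z$. Then $W_1\subset\ker H$, so $l\le k$. We choose a null sequence with the largest possible number $l\ge0$ of equations, and we will construct one with $l+1$ equations.

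After left translations that tend to the identity, we may assume that $0\in\Sigma_i^*$. Subtract from $F_{\Sigma_i}$ a linear combination of the components of $H_i$, so that the resulting function $F_i$ satisfies
\[
b_i:=\nabla_zF_i(0)\in\ker D_zH_i(0).
\]
The coefficients of this combination tend to zero. Thus $F_i$ vanishes on $\Sigma_i$, $F_i\to F_W$, and $g_i:=|b_i|\to0$. There is $r_0>0$ such that, for large $i$,
\[
F_i(\delta_re)\le g_ir-r^2/2\qquad\mbox{for }e\in S,\ 0<r\le r_0.
\]
Together with $\Sigma_i\to W$, this shows that $\delta_rS$ misses $\Sigma_i$ for $2g_i<r\le1$. Hence
\begin{equation}\label{zerolink}
\lk_{\Sigma_i}(\delta_rS)=0\qquad\mbox{for }2g_i<r\le1.
\end{equation}

Suppose that $g_i=0$ for some large $i$. Then $\lim_{r\to0}r^{-2}F_i\circ\delta_r$ vanishes on the blow-up of $\Sigma_i$ at the origin and is negative on $S$. It follows that $W_1^\perp\times\{0\}$ is transversal to $\Sigma_i$ at the origin. Then $\delta_rS$ is a meridian for small $r$, against \eqref{zerolink}.

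We may therefore assume that $g_i>0$, that $b_i/g_i$ converges to a unit vector $b\in\ker H$, and that $\Sigma_i':=(\Sigma_i)_{0,g_i}\to\Sigma'$. By the Taylor formula and \eqref{taylor},
\[
H_i':=g_i^{-1}H_i\circ\delta_{g_i}\to H\qquad\mbox{and}\qquad F_i':=g_i^{-2}F_i\circ\delta_{g_i}\to P_b.
\]
Both limits vanish on $\Sigma'$. By \eqref{bperp}, we have $|z^\perp|\le1$ on $\Sigma'$.

Fix $y\in\Sigma'$ and take $y_i\in\Sigma_i'$ converging to $y$. The homotopy $(\delta_\lambda y)\cdot\delta_3S$, with $0\le\lambda\le1$, stays in $\{|z^\perp|\ge2\}$. In view of \eqref{zerolink}, the sets $y_i^{-1}\Sigma_i'$ eventually have zero linking number with $\delta_3S$. They converge to $y^{-1}\Sigma'$. The maps $(H_i',F_i')(y_i\,\cdot)$ vanish on them and converge to $(H,P_{b_y})$. Here $b_y$ is a unit vector of $\ker H$, by \eqref{shift}.

By Lemma~\ref{slab} below, we can let $y$ vary so that $y^{-1}\Sigma'\to W$, and we may assume that $b_y\to b'$. A diagonal argument gives a null sequence $\Sigma_i''$, with $0\in\Sigma_i''$, along with maps $G_i$ that vanish on $\Sigma_i''$ and converge to $(H,P_{b'})$. If $r_i\to0$ slowly enough, then $(\Sigma_i'')_{0,r_i}$ is still a null sequence, and
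\[
r_i^{-1}G_i\circ\delta_{r_i}\to\big(H(z),\langle b',z\rangle\big).
\]
This limit is surjective, since $b'$ is a unit vector of $\ker H$. This contradicts the maximality of $l$. $\Box$

\medskip\noindent
It remains to prove the following lemma on uniform measures at bounded distance from a plane.

\begin{Lem}\label{slab}
Let $\Sigma\in\cF$ be nonempty, and let $z^\perp$ be bounded on $\Sigma$. Then $W$ belongs to the closure $X(\Sigma)$ of $\{y^{-1}\Sigma:y\in\Sigma\}$.
\end{Lem}
{\sc Proof.}
If $\Sigma'\in X(\Sigma)$, then $X(\Sigma')\subset X(\Sigma)$ and $z^\perp$ is bounded on $\Sigma'$. We replace $\Sigma$ by a member of $X(\Sigma)$ for which the real span $L$ of $\{z:(z,t)\in\Sigma\}$ has least dimension. Now $0\in\Sigma$, and all members of $X(\Sigma)$ have the same span $L$. By compactness of $X(\Sigma)$, there is $C$ such that
\begin{equation}\label{nondeg}
|b|\le C\max\big\{|\langle b,z\rangle|:(z,t)\in y^{-1}\Sigma\cap B_C\big\}\qquad\mbox{for }b\in L,\ y\in\Sigma.
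\end{equation}
We will show that $\Sigma=W$.

By Lemma~\ref{inclusion}, $\Sigma_{y,R}\to W$ as $R\to\infty$, uniformly in $y\in\Sigma$. In particular $W_1\subset L$. Moreover, $\dist(\cdot,\Sigma)$ is bounded on every coset of $W$. Otherwise we could take points of the coset at distance $R\to\infty$ from $\Sigma$ and rescale by $R$ at the nearest points of $\Sigma$. The limit would be a point of $W$ at distance one from $W$.

Set $G_R=R^2F_{\Sigma_{0,R}}\circ\delta_{1/R}$. This function vanishes on $\Sigma$, and $G_R(yx)=R^2F_{\Sigma_{y,R}}(\delta_{1/R}x)$. By \eqref{taylor}, there are vectors $b_{y,R}\in L$ such that
\begin{equation}\label{localquadric}
G_R(yx)=P_{b_{y,R}}(x)+o(1)\qquad\mbox{as }R\to\infty,
\end{equation}
uniformly for $y\in\Sigma$ and for $x$ in bounded subsets of $L\times\R$. These vectors are bounded, due to \eqref{nondeg}. If $b$ is a limit point of $b_{0,R}$, then $\Sigma\subset P_b^{-1}(0)$, and $b\in L\cap W_1^\perp$ by \eqref{bperp}. Comparing \eqref{shift} and \eqref{localquadric} on $y^{-1}\Sigma\cap B_C$, and using \eqref{nondeg} again, we see that $b_{y,R}-b_y\to0$ uniformly in $y$. Therefore $G_R\to P_b$ uniformly on the entire coset $Y=\{z^\perp=b/2\}$, where $P_b=|b|^2/4$.

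Suppose that $b\ne0$. Then we can fix $R$ and $\ep>0$ such that
\[
R^{-s}\int\chi(R^{-4}\|p^{-1}y\|^4)\,d\nu_\Sigma(y)\ge\Phi(0)+\ep\qquad\mbox{for all }p\in Y.
\]
On the other hand, for every $y$ we have
\[
R^{-s}\int\chi(R^{-4}\|p^{-1}y\|^4)\,d\nu_Y(p)=\Phi\big(R^{-2}|z_y^\perp-b/2|^2\big)\le\Phi(0).
\]
We fix $p_0\in Y$ and integrate the first inequality over $B_{p_0,\rho}$ with respect to $\nu_Y$. Since $\chi$ has compact support, Fubini's theorem yields
\[
(\Phi(0)+\ep)\,\kappa\rho^s\le\Phi(0)\,\kappa(\rho+C')^s,
\]
with $C'$ independent of $\rho$. This is false for large $\rho$. Hence $b=0$ and $\Sigma\subset W$, so $\Sigma=W$. $\Box$

\section{Intersections with horizontal planes}\label{planes}

In this section $\mu$ satisfies \eqref{bounds}, and at almost every point its tangent measures are multiples of uniform measures. Up to a $\mu$-null set, $\H^n$ is then a countable union of compact sets $K$ with the following two properties.
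\begin{itemize}
\item[(K1)] For some $M$, we have $M^{-1}r^s\le\mu(B_{x,r})\le Mr^s$ whenever $x\in K$ and $r\le1/M$.
\item[(K2)] If $x_i\in K$ and $r_i\to0$, then every limit of $\mu_{x_i,r_i}$ has the form $\lambda\nu_\Sigma$, with $\lambda>0$ and $0\in\Sigma\in\cF$.
\end{itemize}
To get (K2), one applies Egorov's theorem to the distance of $\mu_{x,r}$ from the compact set of measures $\lambda\nu_\Sigma$ with $0\in\Sigma$ and $M^{-1}\le\lambda\kappa\le M$.

We fix such a set $K$. A sequence $(x_i,r_i)$, with $x_i\in K$ and $r_i\to0$, is {\em admissible} if
\[
r_i^{-s}\mu(B_{x_i,Rr_i}\sm K)\to0\qquad\mbox{for every }R>0.
\]
Along an admissible sequence, $\mu_{x_i,r_i}\to\lambda\nu_\Sigma$ implies $K_{x_i,r_i}\to\Sigma$. One inclusion follows from (K1), the other from admissibility.

\begin{Def}\rm
Let $A$ be a closed set. We say that $\Sigma\in\cF$ is an {\em $\eta$-model} of $A$ at $(p,r)$ if $\varrho(A_{p,r},\Sigma_{p,r})<\eta$. We also set
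\[
A[p,r,\Lambda]=\{x\in B_{p,\Lambda r}:\dist(x,A)\ge r/\Lambda\}.
\]
\end{Def}

\begin{Lem}\label{models}
For every $\Lambda\ge1$ there are $\Lambda'\ge\Lambda$ and $\eta>0$ with the following properties. Let $\Sigma$ and $\Sigma'$ be $\eta$-models of $A$ at $(p,r)$.
\begin{itemize}
\item[(1)] The set $A[p,r,\Lambda']$ is nonempty, and every cycle of dimension at most $k-2$ in $A[p,r,\Lambda]$ bounds in it.
\item[(2)] The set $A[p,r,\Lambda]$ misses $\Sigma\cup\Sigma'$, and $\lk_\Sigma=\lk_{\Sigma'}$ on its $(k-1)$-cycles.
\end{itemize}
\end{Lem}
{\sc Proof.}
We may take $p=0$ and $r=1$. Consider a sequence of counterexamples with $\Lambda_i'\to\infty$ and $\eta_i\to0$. We may assume that $A_i$, $\Sigma_i$ and $\Sigma_i'$ converge to the same $\Sigma\in\cF$. For large $i$, the sets $A_i[0,1,\Lambda]$ lie in one nonempty compact polyhedron $Y\subset\H^n\sm\Sigma$. The homology of $Y$ is finitely generated. By Lemma~\ref{structure}, its generators of dimension at most $k-2$ bound in a compact set $Y'$ with $Y\subset Y'\subset\H^n\sm\Sigma$. Since $Y'\subset A_i[0,1,\Lambda_i']$ for large $i$, property (1) holds. Theorem~\ref{continuity}, applied to the generators of dimension $k-1$, gives (2) for large $i$. $\Box$

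\begin{Lem}\label{parity}
There is $\eta>0$, depending only on $n$ and $k$, with the following property. Let $V\cap W_1=\{0\}$, and let $Q$ be a closed unit cube of $V$ centered at the origin. If a closed set $A$ is sufficiently close to $W$, if $w\in W\cap B_1$, and if $A$ has an $\eta$-model at every $(p,r)\in wQ\times(0,1]$, then $A\cap wQ\ne\emptyset$.
\end{Lem}
{\sc Proof.}
Suppose that $A\cap wQ=\emptyset$. Let $\ell_1<\ell_0\le1$ be powers of two, to be chosen later. We divide $X=Q\times[\ell_1,\ell_0]$ into cells of the forms $R\times\{\ell\}$ and $R\times[\ell/2,\ell]$. Here $\ell$ is a power of two and $R$ is a face, of any dimension, of the grid of mesh $\ell$ on $Q$. To such a cell $e$ we assign the scale $\ell_e=\ell$ and a point $p_e\in wR$. The coset $wV$ is isometric to $\R^k$. Thus, if $e'$ is a face of $e$, then $\ell_{e'}\in\{\ell_e,\ell_e/2\}$ and $d(p_e,p_{e'})\le\sqrt k\,\ell_e$.

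By induction on the dimension, we associate to each cell $e$ of dimension at most $k-1$ a singular chain $h(e)$, in such a way that
\[
\partial h(e)=h(\partial e)\qquad\mbox{and}\qquad h(e)\mbox{ lies in }A[p_e,\ell_e,\Lambda].
\]
Vertices are sent to points, and each step is an application of Lemma~\ref{models}(1). There are only $k$ steps, so $\Lambda$ and the required smallness of $\eta$ depend only on $n$ and $k$.

For a $k$-cell $e$ we define
\[
\sigma(e)=\lk_\Sigma h(\partial e),
\]
where $\Sigma$ is an $\eta$-model of $A$ at $(p_e,\ell_e)$. For small $\eta$, Lemma~\ref{models}(2) shows that the choice of $\Sigma$ is immaterial. A compact set of translations and dilations acts equicontinuously on closed sets. Hence, after decreasing $\eta$, a model at a $(k+1)$-cell $f$ can be used to compute $\sigma$ on all the $k$-faces of $f$. This gives $\sigma(\partial f)=\lk_\Sigma h(\partial\partial f)=0$. Summing over $f$, we obtain
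\begin{equation}\label{cocycle}
\sigma(\partial X)=0.
\end{equation}

The distance of $w\partial Q$ from $W$ is a number $2d_0>0$ independent of $w$. If $A$ is close to $W$, then $\dist(w\partial Q,A)\ge d_0$. Choose $\ell_0$ so small, in terms of $d_0$ and $\eta$, that the empty set is an $\eta$-model at all the cells of $\partial Q\times[\ell_1,\ell_0]$. Since $\dist(wQ,A)>0$, we can choose $\ell_1$ so that the same holds on $Q\times\{\ell_1\}$. Then $\sigma$ vanishes on all these cells.

If $A$ is close enough to $W$, then $W$ is an $\eta$-model at all the cells of $Q\times\{\ell_0\}$. Hence
\[
\sigma(\partial X)=\lk_W h(\partial Q\times\{\ell_0\}).
\]
Balls are convex, so we can construct, cell by cell, a homology between the last cycle and $w\partial Q$ within distance $C\Lambda\ell_0$ of $w\partial Q$. If $\ell_0$ was chosen with $C\Lambda\ell_0<d_0$, we get $\sigma(\partial X)=\lk_W(w\partial Q)=1$. This contradicts \eqref{cocycle}. $\Box$

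\begin{The}[Projection estimate]\label{projection}
Let $(x_i,r_i)$ be admissible and let $K_{x_i,r_i}\to W$. Then for every $V$ we have
\[
\liminf_i|\pi_V(K_{x_i,r_i}\cap B_1)|\ge\kappa\,J(V,W).
\]
\end{The}
{\sc Proof.}
We may assume that $J(V,W)>0$. Take $\eta$ and $Q$ as in Lemma~\ref{parity}. We claim that there is $\ep>0$ with the following property: if $r\le\ep$ and $K$ has no $\eta$-model at $(p,r)$, then for some $y\in K$
\begin{equation}\label{bad}
p\in B_{y,r/\ep}\qquad\mbox{and}\qquad\mu(B_{y,r/\ep}\sm K)>\ep r^s.
\end{equation}
Indeed, the empty set is not a model, so a point $y\in K$ nearest to $p$ satisfies $d(p,y)\le C_\eta r$. If the claim failed along a sequence $\ep\to0$, the pairs $(y,r)$ would form an admissible sequence. Then a subsequence of $K_{p,r}$ would converge to a member of $\cF$, which is a contradiction.

Let $E_i$ be the set of points $p\in B_{x_i,(1+k)r_i}$ such that $K$ has no $\eta$-model at $(p,r)$ for some $r\le r_i$. We apply the $5r$-covering lemma to the balls in \eqref{bad}. By \eqref{ballproj} and admissibility, the outer measure of $\pi_V(E_i)$ is at most
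\[
C\mu(B_{x_i,Cr_i}\sm K)=o(r_i^s).
\]
Fix $\rho<1$. By Lemma~\ref{parity}, the cube $wQ$ meets $K_{x_i,r_i}$ for all $w\in W\cap B_\rho$, outside a set whose projection has measure $o(1)$. Since $K_{x_i,r_i}\to W$, the intersection points are uniformly close to $w$, and lie in $B_1$ for large $i$. By \eqref{jac}, the lower limit in the statement is at least $\kappa\rho^sJ(V,W)$. We let $\rho\to1$. $\Box$

\section{Proof of Theorem~\ref{main}}\label{proofmain}

By Theorem~\ref{known}, condition (c) implies (a) and (b). Conversely, each of (a) and (b) gives the assumptions of Section~\ref{planes}. We fix a set $K$ as in that section. It suffices to prove that $\mu$ has a unique tangent measure, which is flat, at almost every point of $K$.

\medskip
{\em Step 1: counting intersections.}
By (K1), \eqref{ballproj} and a covering argument, $|\pi_V(A)|\le C\mu(A)$ for Borel sets $A\subset K$. Summing over finer and finer partitions, as in 2.10.10 of \cite{Fed}, we get the same bound for the projection counted with multiplicity. Hence there is a bounded Borel function $\theta_V\ge0$ such that
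\begin{equation}\label{count}
\int\#\big(A\cap K\cap\pi_V^{-1}(\xi)\big)\,d\xi=\int_A\theta_V\,d\mu
\end{equation}
for all Borel sets $A$. In particular, almost all cosets of $V$ meet $K$ in a finite set. It follows that almost all of $\{\theta_V>0\}$ is covered by the Borel sets
\[
K^{V,B}=\{y\in K:K\cap B\cap yV=\{y\}\},
\]
where $B$ ranges over the balls with rational center and radius. On each of these sets $\pi_V$ is injective.

Let $\cV$ be a countable dense family of horizontal subgroups of dimension $k$. Almost every $x\in K$ is a density point of $K$ and has the following properties for all $V\in\cV$: it is a Lebesgue point of $\theta_V$ and, if $\theta_V(x)>0$, a density point of some $K^{V,B}$. We fix such a point $x$. Let $\lambda\nu_\Sigma=\lim_i\mu_{x,r_i}$ be any tangent measure at $x$, so that $K_{x,r_i}\to\Sigma$.

\medskip
{\em Step 2: projections of $\Sigma$.}
Let $V\in\cV$. We first show that
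\begin{equation}\label{lower}
|\pi_V(A)|\ge\lambda\,\theta_V(x)\,\nu_\Sigma(A)\qquad\mbox{for compact }A\subset\Sigma.
\end{equation}
We may assume that $\theta_V(x)>0$. For a bounded open set $O\supset A$, apply \eqref{count} to $K^{V,B}\cap x\delta_{r_i}O$. Injectivity of $\pi_V$ gives
\[
\liminf_i|\pi_V(K_{x,r_i}\cap O)|\ge\lambda\,\theta_V(x)\,\nu_\Sigma(O).
\]
By \eqref{usc}, the left side is at most $|\pi_V(\Sigma\cap\overline O)|$. Letting $O$ shrink to $A$, we obtain \eqref{lower}.

Next we prove that
\begin{equation}\label{equal}
J(V,W_y)=\lambda\,\theta_V(x)\qquad\mbox{for every }y\in\Sigma^*.
\end{equation}
By \eqref{jac} and \eqref{usc},
\begin{equation}\label{smallballs}
\limsup_{r\to0}\frac{|\pi_V(\Sigma\cap B_{y,r})|}{\kappa r^s}\le J(V,W_y),
\end{equation}
so \eqref{lower} yields $J(V,W_y)\ge\lambda\theta_V(x)$. For the converse, choose $y_i\in K_{x,r_i}$ converging to $y$, and set $x_i=x\delta_{r_i}y_i$. If $\rho_i/r_i\to0$ slowly enough, then $(x_i,\rho_i)$ is admissible and
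\[
\mu_{x_i,\rho_i}\to\lambda\cL_{W_y},\qquad \rho_i^{-s}\int_{B_{x_i,\rho_i}}|\theta_V-\theta_V(x)|\,d\mu\to0.
\]
Theorem~\ref{projection} and \eqref{count} now give
\[
\kappa J(V,W_y)\le\lim_i\rho_i^{-s}\int_{B_{x_i,\rho_i}}\theta_V\,d\mu=\kappa\lambda\theta_V(x).
\]
This proves \eqref{equal}.

We draw two consequences. First, by continuity of $J$, the function $J(\cdot,W_y)/\lambda$ depends only on $x$. Then Lemma~\ref{twoplanes} shows the following.
\begin{itemize}
\item[(i)] At most two pairs $(\lambda,W_y)$ occur, as $\lambda\nu_\Sigma$ ranges over the tangent measures at $x$ and $y$ ranges over $\Sigma^*$.
\end{itemize}
Second, \eqref{equal}, \eqref{smallballs} and the Vitali covering theorem give equality in \eqref{lower} for compact sets $A\subset\Sigma^*$. Here we use that $\nu_\Sigma$-null subsets of $\Sigma$ have null projection, by \eqref{ballproj}. Thus the projections of two disjoint compact subsets of $\Sigma^*$ overlap in a null set. This implies the following.
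\begin{itemize}
\item[(ii)] No coset of a horizontal subgroup of dimension $k$ meets $\Sigma^*$ transversally at two distinct points.
\end{itemize}
Indeed, transversality is stable, so we could take the subgroup in $\cV$. Then all nearby cosets would meet two disjoint compact pieces of $\Sigma^*$.

\medskip
{\em Step 3: $\Sigma$ is a subgroup.}
By (i), the continuous map $y\mapsto W_y$ is locally constant. Take a connected open piece of $\Sigma^*$ on which it equals $W$. The left invariant vector fields of $W_1$ are tangent to this piece. We claim that $\Sigma$ contains an open piece of a coset of $W$. If $W_1$ is not isotropic, this is clear, since a bracket of these fields is a nonzero multiple of $\partial_t$.

If $W_1$ is isotropic, then $k=n$. Write $z=(a,b)\in\R^n\times\R^n$. After a unitary rotation, we have $W_1=\{a=0\}$. Our piece is foliated by pieces of cosets of $W_1\times\{0\}$, and by analyticity the whole cosets lie in $\Sigma$. Hence $\Sigma$ contains the image of an analytic map
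\[
\Psi(\tau,b)=(a(\tau),0,t(\tau))\cdot(0,b,0),\qquad(\tau,b)\in I\times\R^n,
\]
where $I$ is an open interval and $\Psi$ is an immersion at some point. By Lemma~\ref{structure}, there is a dense open set $O\subset I\times\R^n$ on which $\Psi$ is an immersion with values in $\Sigma^*$. At these values $W_y=W$. If $a(\cdot)$ is constant, the claim holds. Otherwise we compute
\[
\Psi(\tau,b)^{-1}\Psi(\tau',b')=\big(\Delta a,\ b'-b,\ \Delta t+2\langle\Delta a,b+b'\rangle\big),
\]
where $\Delta a=a(\tau')-a(\tau)$ and $\Delta t=t(\tau')-t(\tau)$. Choose $(\tau,b)\in O$, then $\tau'$ with $\Delta a\ne0$, and then $b'$ so that the last coordinate vanishes. We move $(\tau',b')$ slightly into $O$, and restore this equation by a small change of $b$, keeping $(\tau,b)$ in $O$. Take a symmetric matrix $T$ with $T\Delta a=b'-b$. The graph of $T$ is a horizontal subgroup transversal to $W_1$, and one of its cosets contains both $\Psi(\tau,b)$ and $\Psi(\tau',b')$. This contradicts (ii), and proves the claim.

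By analyticity, $\Sigma$ contains a whole coset of $W$. Since $0\in\Sigma$, Lemma~\ref{inclusion} gives $\Sigma=W$.

\medskip
We have shown that all tangent measures at $x$ are flat. By (i), there are at most two of them. They form the limit set, as $r\to0$, of the continuous and precompact curve $r\mapsto\mu_{x,r}$. This set is connected, hence it is a single measure. Theorem~\ref{known} concludes the proof. $\Box$

\section{Proof of Theorem~\ref{counter} and remarks on the other dimensions}

For $l\ge1$ we set
\[
\ep_l=l^{-1/2},\qquad N_l=4^{l^2},\qquad c_l=\frac1{2\pi}\int_0^{2\pi}e^{i\ep_l\sin v}\,dv=1-\frac1{4l}+O(l^{-2}).
\]
Notice that $0<c_l<1$. We also set
\[
M_l=c_1\cdots c_l,\qquad L_l=1/M_l,\qquad\vartheta_l(u)=\sum_{q=1}^l\ep_q\sin(N_qu),
\]
with $N_0=M_0=L_0=1$ and $\vartheta_0=0$. For small $r>0$, let $\ell(r)$ be the index $l$ such that $1/N_{l+1}<r\le1/N_l$. Then $L_l$ is comparable to $l^{1/4}$, and $L_{\ell(r)}$ is comparable to $|\log r|^{1/8}$.

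\begin{Lem}\label{curves}
There are continuous curves $\Gamma_1,\Gamma_2:\R\to\H^1$ such that, for all $u,\tau\in\R$ and all small $h\ne0$,
\begin{align}
d\big(\Gamma_1(u)^{-1}\Gamma_1(u+h),\,(hL_le^{i\vartheta_l(u)},0)\big)&\le C\sqrt{\ep_l}\,L_l|h|,&&l=\ell(|h|),\label{first}\\
d\big(\Gamma_2(\tau)^{-1}\Gamma_2(\tau+h),\,(0,M_lh)\big)&\le C\ep_l\sqrt{M_l|h|},&&l=\ell(\sqrt{|h|}).\label{second}
\end{align}
\end{Lem}
{\sc Proof.}
Let $\gamma_l(u)=L_l\int_0^ue^{i\vartheta_l}$. Then
\[
\gamma_l'(u)-\gamma_{l-1}'(u)=L_{l-1}e^{i\vartheta_{l-1}(u)}p_l(N_lu),\qquad p_l(v)=c_l^{-1}e^{i\ep_l\sin v}-1.
\]
The periodic function $p_l$ has mean zero and $|p_l|\le C\ep_l$. Moreover, $|\vartheta_l'|\le C\ep_lN_l$. Integrating by parts, we see that the increment of $\gamma_q-\gamma_{q-1}$ on an interval of length $|h|$ is at most $C\ep_qL_q(1+|h|N_{q-1})/N_q$. Hence $\gamma_q$ converges locally uniformly to a curve $\gamma$. For $l=\ell(|h|)$, the sum of these bounds over $q>l$ is at most $C\ep_lL_l|h|$, while $\vartheta_l$ oscillates by at most $C\ep_l$ on the interval. Thus
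\begin{equation}\label{planar}
\gamma(u+h)-\gamma(u)=hL_l\big(e^{i\vartheta_l(u)}+O(\ep_l)\big).
\end{equation}
In particular, $\gamma$ is locally H\"older continuous with any exponent less than one. Using the Young integral, we define
\[
\Gamma_1(u)=\Big(\gamma(u),\ 2\int_0^u\omega(\gamma,d\gamma)\Big).
\]
The vertical coordinate of $\Gamma_1(u)^{-1}\Gamma_1(u+h)$ is $2\int_u^{u+h}\omega(\gamma-\gamma(u),d\gamma)$. By successive bisections, it is the sum of the terms
\[
2\,\omega\big(\gamma(m)-\gamma(m-h'),\,\gamma(m+h')-\gamma(m)\big)
\]
over all dyadic subintervals, where $m$ is the midpoint and $h'=2^{-q-1}h$ in generation $q$. By \eqref{planar} at $m$, each of the $2^q$ terms of generation $q$ is at most $C\ep_l4^{-q}h^2L_{l+q+1}^2$ in absolute value. Their total is $O(\ep_lh^2L_l^2)$. Together with \eqref{planar}, this gives \eqref{first}.

For the second curve, define $a_l>0$ by $2a_l^2=M_{l-1}-M_l$. Then $a_l$ is comparable to $\ep_l\sqrt{M_l}$. Starting from $(\zeta_0,t_0)(\tau)=(0,\tau)$, we set
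\[
(\zeta_l,t_l)=(\zeta_{l-1},t_{l-1})\cdot(\xi_l,\rho_l),\qquad\xi_l(\tau)=a_lN_l^{-1}e^{iN_l^2\tau},
\]
where $\rho_l$ is the primitive with mean zero of $4\omega(\xi_l,\zeta_{l-1}')$. The latter function is a trigonometric polynomial with frequencies $\pm(N_l^2-N_q^2)$, $q<l$. It follows that
\[
|\rho_l|\le Ca_lN_l^{-3}\sum_{q<l}a_qN_q\le Ca_l^2N_l^{-2}.
\]
Hence $(\zeta_l,t_l)$ converges uniformly to a curve $\Gamma_2$, and its distance from $\Gamma_2$ is at most $Ca_l/N_{l+1}$. Since $\omega(\xi_l,\xi_l')=a_l^2$, the group law gives
\[
t_l'-2\omega(\zeta_l,\zeta_l')=t_{l-1}'-2\omega(\zeta_{l-1},\zeta_{l-1}')-2a_l^2=M_l,
\]
where the last equality follows by induction. Therefore the group increment of $(\zeta_l,t_l)$ from $\tau$ to $\tau+h$ is
\[
\Big(\zeta_l(\tau+h)-\zeta_l(\tau),\ M_lh+2\int_\tau^{\tau+h}\omega(\zeta_l-\zeta_l(\tau),\zeta_l')\Big).
\]
As $|\zeta_l'|\le Ca_lN_l$, this point is within distance $Ca_lN_l|h|$ of $(0,M_lh)$. The element $(0,M_lh)$ is central, so the triangle inequality bounds the left side of \eqref{second} by $Ca_l(N_l|h|+1/N_{l+1})$. For $l=\ell(\sqrt{|h|})$, this is at most $Ca_l\sqrt{|h|}$. $\Box$

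\medskip
We now prove Theorem~\ref{counter}. Let $j=2n-k$, so that $1\le j\le n-1$ and $s=j+2$. We place $\Gamma_1$ and $\Gamma_2$ in the copies of $\H^1$ with coordinates $(z_1,t)$ and $(z_2,t)$, respectively. We identify $\R^{j-1}$ with the horizontal subgroup spanned by the real axes of $z_3,\dots,z_{j+1}$. These three subgroups commute. Define
\[
\Psi(u,v,\tau)=\Gamma_1(u)\cdot v\cdot\Gamma_2(\tau),
\]
and let $\mu$ be the image under $\Psi$ of the Lebesgue measure on a small open cube $U\subset\R\times\R^{j-1}\times\R$. A group increment of $\Psi$ is the product of the increments of its three factors. Its horizontal coordinates control the norms of the first two increments, by \eqref{first}, and then the triangle inequality controls the third. If $U$ is small, Lemma~\ref{curves} thus gives
\begin{equation}\label{proper}
d\big(\Psi(u,v,\tau),\Psi(u+h,v',\tau+h')\big)\ge c\Big(|h|\,\big|\log|h|\big|^{1/8}+|v'-v|+\frac{|h'|^{1/2}}{|\log|h'||^{1/16}}\Big)
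\end{equation}
for parameters in $U$.

Fix $(u,v,\tau)\in U$ and let $x=\Psi(u,v,\tau)$. For $l=\ell(r)$, we consider
\[
\Psi_r(\alpha,\beta,\sigma)=\delta_{1/r}\Big(x^{-1}\Psi\big(u+rM_l\alpha,\ v+r\beta,\ \tau+r^2L_l\sigma\big)\Big).
\]
The change of parameters has Jacobian $r^{j+2}M_lL_l=r^s$. This is the cancellation on which the example rests: $\mu_{x,r}$ is exactly the image under $\Psi_r$ of the Lebesgue measure on a box, and these boxes exhaust $\R^{j+1}$ as $r\to0$.

Fix $\alpha,\sigma\ne0$. For small $r$, the indices $\ell(rM_l|\alpha|)$ and $\ell(r\sqrt{L_l|\sigma|})$ differ from $l$ by at most one. Since $L_{l+1}/L_l\to1$ and $\vartheta_{l+1}-\vartheta_l\to0$, Lemma~\ref{curves} yields
\[
\Psi_r(\alpha,\beta,\sigma)-\big(\alpha e^{i\vartheta_l(u)},0,\beta,0,\dots,0;\,\sigma\big)\to0.
\]
By \eqref{proper}, the preimages under $\Psi_r$ of a bounded set remain bounded as $r\to0$. Dominated convergence then gives
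\begin{equation}\label{rotating}
\mu_{x,r}-\cL_{W(\vartheta_{\ell(r)}(u))}\to0\quad\mbox{weakly},
\end{equation}
where $W(\vartheta)=\big(e^{i\vartheta}\R\times\{0\}\times\R^{j-1}\times\{0\}\big)\times\R$.

The number $\cL_{W(\vartheta)}(B_1)$ is positive, finite and independent of $\vartheta$, and $\partial B_1$ is negligible for these measures. Hence \eqref{bounds}, (a) and (b) hold at every point of $\Psi(U)$.

Since $\sum\ep_l^2=\infty$, the partial sums $\vartheta_l(u)$ of our lacunary series are unbounded for almost every $u$, see Chapter V, Section 6 of \cite{Zyg}. Their increments tend to zero, so every angle is a limit point of $\vartheta_l(u)$ modulo $\pi$. By \eqref{rotating}, the tangent measures at $\mu$-a.e. point are exactly the measures $\cL_{W(\vartheta)}$, with $\vartheta\in\R/\pi\Z$.

Finally, let $f$ be as in the statement, and suppose that $\mu(f^{-1}(0))>0$. At a density point of $f^{-1}(0)$, all tangent measures are supported in the kernel of the differential of $f$. This is a subgroup of topological dimension $j+1$, so it cannot contain all the subgroups $W(\vartheta)$. This contradiction concludes the proof. $\Box$

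\subsection{Other distances and other dimensions}\label{remaining}

Conditions \eqref{bounds}, (b) and (c) do not depend on the homogeneous distance. Our results on the Marstrand--Mattila criterion therefore hold for all such distances. By \eqref{rotating}, the measure of Theorem~\ref{counter} has a density for every homogeneous distance that is invariant under rotations of $z_1$. In particular, Preiss's theorem also fails for the Carnot--Carath\'eodory distance of $\H^n$, for every $n\ge2$.

We return to the Kor\'anyi distance and to the dimensions not covered by our two theorems. Noninteger dimensions are excluded by \cite{CT}, and for $s=2n+2$ the measure is absolutely continuous. For $s=1$, an open stratum of the support of a uniform measure is a horizontal arc, on which the measure is a multiple of length. A small ball of radius $r$ centered on the arc contains length exactly $2r$, so the arc is a geodesic for the Kor\'anyi distance, namely a horizontal segment. By analyticity and uniformity the measure is flat, and rectifiability follows from \cite{AM}.

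There remains $s=2$ with $n\ge2$, which we do not settle. Here the only vertical subgroup is the center. It cannot rotate, so the construction of this section does not apply. It has no horizontal complementary subgroup, so the argument of Section~\ref{planes} does not apply either.

\end{document}
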